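\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\suz}{s^{-1}(0)}

\begin{document}

\title{Crossing probabilities of random nodal sets\\
of elliptic pseudo-differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the large components of the nodal set of a Gaussian random sum of the
eigensections, with eigenvalues below $L$, of an elliptic self-adjoint
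pseudo-differential operator on a closed manifold. The limiting covariance of this model
changes sign and is not integrable, so that neither the FKG inequality nor the usual
decoupling estimates apply. We show that, for monotone events, positive association and
independence both hold up to a power which does not depend on $L$. We deduce
Russo--Seymour--Welsh estimates, up to the macroscopic scale, for the nodal lines of random
sums of Laplace eigenfunctions on the round sphere, the projective plane and the square
torus. On every closed Riemannian surface, we obtain a power law bound on the size of the
nodal domains, together with nests of logarithmic depth. Random real plane curves and
stationary planar fields are treated as examples.

\medskip
Keywords: random nodal sets, pseudo-differential operator, percolation, correlation
inequality.

\medskip
\textsc{Mathematics subject classification 2020}: 60G60, 58J40, 60K35, 60E15.
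\end{abstract}

\section*{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq1$, endowed with a smooth
positive density $|dy|$ and with the distance $d$ of an auxiliary Riemannian metric. Let
$E$ be a Euclidean real line bundle over $M$. Let $P$ be a classical elliptic
pseudo-differential operator of order $m>0$ acting on the sections of $E$, self-adjoint and
bounded from below, with principal symbol $\sigma_P$. For $L>0$ we set
\[
U_L=\bigoplus_{\mu\leq L}\ker(P-\mu\,\mathrm{Id}),\qquad \lambda=L^{1/m}.
\]
A random section of $U_L$ is a sum $s=\sum\xi_is_i$, where $(s_i)$ is an
$L^2$-orthonormal basis of $U_L$ and the $\xi_i$ are independent standard Gaussian
variables. It oscillates at the scale $1/\lambda$.

D.~Gayet and J.-Y.~Welschinger \cite{GW1} asked for the typical topology of the nodal set
$\suz$. They proved that its expected Betti numbers are $O(\lambda^n)$, and later that this
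order is attained \cite{GW2}. For the Laplacian, the asymptotic number of components and
the distribution of their topological types are known \cite{NS,SW}. These results do not
tell how the nodal set sits in $M$. Does it have large components? Which isotopy classes do
they realize? Is there a giant nodal domain?

On surfaces, the expected answer is the one proposed by E.~Bogomolny and C.~Schmit
\cite{BS} for monochromatic waves: nodal lines should behave like the interfaces of
critical percolation. The basic form of this prediction is the Russo--Seymour--Welsh (RSW)
property, which states that crossing probabilities stay away from $0$ and $1$ at all
scales. V.~Beffara and D.~Gayet \cite{BG} proved it for the Bargmann--Fock field. Their
theorem was extended to slower decays of the covariance \cite{RV,MV,KST} and to Kostlan
polynomials on the sphere \cite{BMW}. All these works use the Fortuin--Kasteleyn--Ginibre
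(FKG) inequality, which for a Gaussian field amounts to the non-negativity of the
covariance \cite{Pitt}. This excludes the spaces $U_L$. For the Laplacian of a surface, the
rescaled covariance converges to a multiple of $J_1(|x|)/|x|$, which changes sign and is
not integrable. Without the FKG inequality, RSW estimates were obtained in \cite{BG2} for
small perturbations of some lattice models. S.~Muirhead, A.~Rivera and H.~Vanneuville
\cite{MRV} proved that the non-zero level lines of very general planar fields are bounded,
and left the case of the nodal lines as a conjecture.

Our main result is the RSW property for random sums of eigenfunctions. A \emph{ribbon} in a
surface is the image $V$ of a smooth embedding of $I\times[0,1]$, where $I$ is a circle or
a compact interval. We say that $\suz$ \emph{runs along} $V$ if it meets every path of $V$
from $I\times\{0\}$ to $I\times\{1\}$. For generic $s$, this means that $V$ contains a
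component of $\suz$ isotopic to its core when $I$ is a circle, and an arc of $\suz$ joining
its two ends when $I$ is an interval.

\begin{thm}\label{main}
Let $M$ be the round two-sphere, the round projective plane or the square flat two-torus.
Let $P$ be the Laplace--Beltrami operator, acting on functions or, on the projective plane,
on the sections of the tautological bundle. Let $V_1,\dots,V_k$, $k\geq1$, be disjoint
ribbons in $M$. Then there exists $c>0$ such that for all large $L$,
\[
c\ \leq\ \PP\big(\suz\text{ runs along each of }V_1,\dots,V_k\big)\ \leq\ 1-c .
\]
\end{thm}

Thus any given system of disjoint closed curves on the sphere is followed, as closely as
one wishes, by components of the nodal set, with a probability that does not tend to zero.
On the torus, every primitive homology class is realized by a nodal line with a probability
bounded from below.

Global symmetries are not needed for the next result. It covers the Laplace--Beltrami
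operator of any closed Riemannian surface and the Dirichlet-to-Neumann operator of any
compact Riemannian three-manifold with connected boundary, which are the two examples of
\cite{GW1}.

\begin{thm}\label{nests}
Assume that $n=2$ and that $\sigma_P(\xi)=|\xi|_g^m$ for a Riemannian metric $g$, with
distance $d$. There exist $\eta,C>0$ such that for all large $L$, all $x\in M$ and all
$1\leq R\leq\lambda$, the following holds with probability at least $1-CR^{-\eta}$: at
least $\eta\log R$ components of $\suz$ bound discs which contain $x$ and lie in
$B(x,R/\lambda)$. Moreover, the expected area of the largest component of
$M\setminus\suz$ is at most $C\lambda^{-\eta/2}$.
\end{thm}

For an arbitrary operator, we prove a qualitative form of criticality.

\begin{thm}\label{general}
Assume that $n=2$.
\begin{enumerate}
\item For every $\epsilon>0$ there exists $\delta>0$ such that for all large $L$, with
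probability at least $1-\epsilon$, the set $\suz$ has a component of diameter at least
$\delta$.
\item The expected area of the largest component of $M\setminus\suz$ tends to zero as
$L\to\infty$.
\end{enumerate}
\end{thm}

These theorems rest on two inequalities, valid in every dimension, which replace positive
association and independence. Let $D\subset M$ be compact and let $\nu$ be a continuous
unit section of $E$ over a neighbourhood of $D$. A Borel set $\cA$ of continuous sections
is \emph{$(D,\nu)$-increasing} if
\begin{equation}\label{incr}
s\in\cA\quad\text{and}\quad\langle t-s,\nu\rangle\geq0\text{ on }D
\qquad\text{imply}\qquad t\in\cA .
\end{equation}
For functions, $\nu=1$ and $\nu=-1$ give the usual increasing and decreasing events
supported by $D$. The sign of $\nu$ may differ from one part of $D$ to another.

\begin{thm}\label{corr}
For every $n$ and every $P$ as above, there exist $C,\rho\geq1$ such that the following
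holds for all large $L$ and all $k\geq1$. For $1\leq i\leq k$, let $\cA_i$ be
$(D_i,\nu_i)$-increasing, where $\nu_i$ is defined on the $\rho/\lambda$-neighbourhood of
$D_i$.
\begin{enumerate}
\item If the pairs $(D_i,\nu_i)$ are all equal, then
$\PP(\bigcap\cA_i)\geq\prod\PP(\cA_i)^{C}$.
\item If the $D_i$ are at mutual distances at least $2/\lambda$, then
$\PP(\bigcap\cA_i)\leq\prod\PP(\cA_i)^{1/C}$.
\end{enumerate}
\end{thm}

The idea is the following. By the formula of M.~Bou\'e and P.~Dupuis \cite{BD},
$-\log\PP(\cA)$ is the least energy of an adapted drift which steers a Brownian motion of
$U_L$ into $\cA$. A larger drift does as well when $\cA$ is increasing. Since $U_L$
contains all the low frequencies, several of its elements always have a common majorant in
$U_L$ of comparable energy, and majorants can be localized.

Combining optimal drifts is the method by which C.~Borell \cite{Borell} and J.~Lehec
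\cite{Lehec} proved the Pr\'ekopa--Leindler and Brascamp--Lieb inequalities. An FKG
inequality up to a power was found by B.~Bollob\'as and O.~Riordan \cite[\S3]{BR} for
product measures on products of posets, and they too applied it to percolation. To pass
from Theorem \ref{corr} to Theorem \ref{main} we follow the scheme of V.~Tassion
\cite{Tassion}, which was first carried over to the sphere in \cite{BMW}.

The first section deals with a general class of Gaussian sections, for which we prove the
correlation inequalities and construct circuits. In the second one we show that $U_L$
belongs to this class and prove the four theorems above. The third section treats two
examples, random real plane curves and stationary planar fields. In particular, Theorem
\ref{plane} proves the conjecture of \cite{MRV} for a class of fields which contains the
local limits of $U_L$. The fourth section lists what remains open, including the case of a
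single eigenspace, which our method does not reach. The spectral estimates are gathered in
the Appendix.

\tableofcontents

\section{Monotone events for random sections}\label{sec1}

In this section, $X$ is a complete connected Riemannian manifold of dimension $n$ with
distance $d$ and a smooth positive density $dx$, and $E$ is a Euclidean real line bundle
over $X$, with its metric connection $\nabla$. Let $(H,\|\cdot\|)$ be a separable Hilbert
space of continuous sections of $E$, with an orthonormal basis $(e_i)$. We assume that the
Gaussian series $f=\sum\xi_ie_i$ almost surely converges locally uniformly. Balls are open,
and for a continuous section $h$ we set
\[
h^*(x)=\sup_{B(x,1)}|h| .
\]

\subsection{Controlled spaces and majorants}

\begin{defin}\label{controlled}
Let $A\geq1$. The space $H$ is \emph{$A$-controlled} if the following conditions hold for
all $x\in X$ and $r\geq1$.
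\begin{itemize}
\item[(C1)] The volume of $B(x,r)$ lies between $1/A$ and $Ar^n$.
\item[(C2)] Every $h\in H$ satisfies $\|h^*\|_{L^2}\leq A\|h\|$.
\item[(C3)] There is an operator $T:L^2(X,E)\to H$ of norm at most $A$, independent of $x$
and $r$, whose kernel satisfies $|T(x,y)|\leq A(1+d(x,y))^{-2n-2}$ and
\[
\Big|\int_{B(x,r)}T(x,y)\nu(y)\,dy-\nu(x)\Big|\leq\frac14+\frac Ar
\]
for every continuous unit section $\nu$ over $B(x,r)$.
\item[(C4)] The section $f$ is almost surely $C^2$, its one-jet at $x$ is a non-degenerate
Gaussian vector, $\EE|f(x)|^2\geq1/A$ and $\EE\sup_{B(x,1)}|\nabla f|\leq A$.
\end{itemize}
\end{defin}

By (C1) and (C2), $\sup|h|\leq A^{3/2}\|h\|$ for $h\in H$. Since
$|h_1^*-h_2^*|\leq(h_1-h_2)^*$, the map $h\mapsto h^*$ is continuous from $H$ to $L^2(X)$.

\begin{exa}\label{stationary}
Let $f$ be a centred stationary Gaussian field on $\R^2$ with covariance
$\int e^{i\langle x-y,\xi\rangle}\phi(\xi)\,d\xi$, where $\phi\geq0$ is even and
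\begin{equation}\label{density}
\inf_{|\xi|<\epsilon}\phi(\xi)>0\ \text{ for some }\epsilon>0,\qquad
\sup_\xi\,(1+|\xi|)^{11}\phi(\xi)<\infty .
\end{equation}
Its Cameron--Martin space $H$ consists of the real functions $h$ for which
$\int|\hat h|^2/\phi$ is finite, and this integral equals $\|h\|^2$ up to a constant
factor. This space is $A$-controlled for some $A$. Indeed, it embeds continuously in
$W^{2,2}(\R^2)$, so that (C2) follows from the Sobolev inequality on unit discs. For (C3),
take the Fourier multiplier by a smooth even real function supported in
$\{|\xi|<\epsilon\}$ and equal to $1$ at the origin. It is the convolution by a Schwartz
function of integral one. Finally, the covariance is of class $C^8$, so that $f$ is almost
surely $C^3$, and (C4) holds since $\phi$ is positive on an open set.
\end{exa}

\begin{lem}\label{majorant}
Let $H$ be $A$-controlled. There exist $\rho,C_0\geq1$, depending only on $n$ and $A$, with
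the following property. Let $D\subset X$ be compact and let $\nu$ be a continuous unit
section over the $\rho$-neighbourhood of $D$. Then there is a linear map $S:L^2(X)\to H$ of
norm at most $C_0$ such that for every $a\geq0$ in $L^2(X)$ and every $x\in D$,
\[
\langle Sa(x),\nu(x)\rangle\geq\inf_{B(x,1)}a .
\]
\end{lem}

\begin{proof}
By (C1), the integrals $\int(1+d(x,y))^{-n-1}dy$ are bounded by some $K=K(n,A)$. We set
$\rho=4A(1+2K)$ and
\[
w(x)=\int_X\big(1+d(x,y)/\rho\big)^{-n-1}a(y)\,dy .
\]
Schur's test gives $\|w\|_{L^2}\leq\rho^{n+1}K\|a\|_{L^2}$. Assume that $a\geq0$. Then
$w(x)\geq2^{-n-1}A^{-1}\inf_{B(x,1)}a$. By the triangle inequality,
$q^{-1}w(x)\leq w(y)\leq qw(x)$ with $q=(1+d(x,y)/\rho)^{n+1}$, so that
\[
|w(y)-w(x)|\leq(q-1)\,w(x)\leq\rho^{-1}(1+d(x,y))^{n+1}\,w(x).
\]
Extend $\nu$ by zero. For $x\in D$, the difference $T(w\nu)(x)-w(x)\nu(x)$ equals
\begin{multline*}
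w(x)\Big(\int_{B(x,\rho)}T(x,y)\nu(y)\,dy-\nu(x)\Big)
+w(x)\int_{X\setminus B(x,\rho)}T(x,y)\nu(y)\,dy\\
+\int_XT(x,y)\big(w(y)-w(x)\big)\nu(y)\,dy .
\end{multline*}
By (C3), its norm is at most $(1/4+A/\rho+2AK/\rho)\,w(x)=w(x)/2$. Hence
$\langle T(w\nu)(x),\nu(x)\rangle\geq w(x)/2$, and we can take $Sa=2^{n+2}A\,T(w\nu)$.
\end{proof}

\subsection{The correlation inequalities}

Increasing events are defined by (\ref{incr}), and $\PP(\cA)$ stands for $\PP(f\in\cA)$.

\begin{thm}\label{abstract}
Let $H$ be $A$-controlled, let $\rho$ and $C_0$ be given by Lemma \ref{majorant}, and set
$C_1=A^2C_0^2$. For $1\leq i\leq k$, let $\cA_i$ be $(D_i,\nu_i)$-increasing, where $\nu_i$
is defined on the $\rho$-neighbourhood of the compact set $D_i$. If the pairs $(D_i,\nu_i)$
are all equal, then
\begin{equation}\label{lower}
\PP\Big(\bigcap_i\cA_i\Big)\geq\prod_i\PP(\cA_i)^{C_1}.
\end{equation}
If the $D_i$ are at mutual distances at least $2$, then
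\begin{equation}\label{upper}
\PP\Big(\bigcap_i\cA_i\Big)\leq\prod_i\PP(\cA_i)^{1/C_1}.
\end{equation}
\end{thm}

\begin{proof}
Let $\beta=(\beta_i)$ be a sequence of independent standard Brownian motions on $[0,1]$. We
realize $f$ as $\sum\beta_i(1)e_i$ and identify $H$ with $\ell^2$. A \emph{drift} is a
predictable $H$-valued process $u$ such that $\int_0^1\|u_t\|^2dt$ is almost surely finite.
The Bou\'e--Dupuis formula states that for every bounded Borel function $F$ on the space of
paths,
\[
-\log\EE\,e^{-F(\beta)}=\inf_u\ \EE\Big[\frac12\int_0^1\|u_t\|^2dt
+F\Big(\beta+\int_0^{\cdot}u_t\,dt\Big)\Big],
\]
the infimum being taken over all drifts. See \cite{BD} when $H$ has finite dimension and
\cite[Theorem 2]{BDM} in general. For a Borel set $\cA$ of sections and $N>0$, it gives
\begin{align*}
J_N(\cA)&:=-\log\Big(\PP(\cA)+e^{-N}\big(1-\PP(\cA)\big)\Big)\\
&\phantom{:}=\inf_u\Big[\frac12\,\EE\int_0^1\|u_t\|^2dt
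+N\,\PP\Big(f+\int_0^1u_t\,dt\notin\cA\Big)\Big].
\end{align*}
Note that $J_N(\cA)\to-\log\PP(\cA)$ as $N\to\infty$.

Assume first that all the pairs are equal to $(D,\nu)$, and let $S$ be given by Lemma
\ref{majorant}. Given drifts $u^1,\dots,u^k$, we set
\[
v_t=Sa_t,\qquad\text{where}\quad a_t=\Big(\sum_i\big((u^i_t)^*\big)^2\Big)^{1/2}.
\]
This is a continuous function of $(u^1_t,\dots,u^k_t)$, and
$\|v_t\|^2\leq C_1\sum_i\|u_t^i\|^2$ by (C2). Thus $v$ is a drift. For $x\in D$ we have
$a_t\geq|u^i_t(x)|$ on $B(x,1)$, so that $\langle v_t-u^i_t,\nu\rangle\geq0$ on $D$. After
integration in $t$, we see that $f+\int v_t\,dt$ belongs to $\cA_i$ whenever
$f+\int u^i_t\,dt$ does. Therefore
\[
\PP\Big(f+\int_0^1v_t\,dt\notin\bigcap_i\cA_i\Big)
\leq\sum_i\PP\Big(f+\int_0^1u^i_t\,dt\notin\cA_i\Big).
\]
Taking the infimum over the $u^i$, we get $J_N(\bigcap\cA_i)\leq C_1\sum J_N(\cA_i)$, and
(\ref{lower}) follows as $N\to\infty$.

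Assume now that the $D_i$ are at mutual distances at least $2$, so that their open
$1$-neighbourhoods $D_i'$ are disjoint. Let $S_i$ be the map associated with $(D_i,\nu_i)$.
Given a drift $u$, we set $v^i_t=S_i(u_t^*\mathbf 1_{D_i'})$. These are drifts,
$\sum_i\|v^i_t\|^2\leq C_1\|u_t\|^2$, and $\langle v_t^i-u_t,\nu_i\rangle\geq0$ on $D_i$.
Hence $f+\int v^i_t\,dt$ belongs to $\cA_i$ whenever $f+\int u_t\,dt$ belongs to
$\bigcap_j\cA_j$. This gives $\sum J_N(\cA_i)\leq C_1J_{kN}(\bigcap\cA_i)$, and
(\ref{upper}) follows as $N\to\infty$.
\end{proof}

\subsection{Circuits in the presence of symmetries}\label{symmetric}

From now on in this section, $n=2$. Where $E$ is trivialized, a path is called positive or
negative if $f$ has this sign along it. A \emph{circuit} of an annulus is a Jordan curve in
it which separates its two boundary components. By (C4) and Bulinskaya's lemma, almost
surely $f$ vanishes transversally, and so does its restriction to any given smooth arc. The
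usual planar duality therefore holds almost surely in any given rectangle or annulus:
\begin{itemize}
\item either a positive path joins two given opposite sides of the rectangle, or a negative
path joins the two others, and not both;
\item either the annulus has a positive circuit, or a negative path joins its boundary
components;
\item if the annulus has no circuit of either sign, then a nodal arc joins its boundary
components.
\end{itemize}

In this subsection, $X$ is either the Euclidean plane with the trivial bundle, in which case
we set $\lambda=\infty$, or one of the surfaces of Theorem \ref{main}, with one of the
bundles considered there and with distances multiplied by $\lambda$. In the round cases, $G$
denotes the group of all isometries. In the flat cases, it denotes the group generated by
the translations and the symmetries of the square.

\begin{thm}\label{circuits}
Assume that $H$ is $A$-controlled and that the law of $f$ is $G$-invariant. There exist
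$c,\delta,\lambda_0>0$, depending only on $A$, such that if $\lambda\geq\lambda_0$, then
for all $x\in X$ and $0<r<\delta\lambda$, the annulus $B(x,2r)\setminus B(x,r)$ has a
positive circuit with probability at least $c$.
\end{thm}

Since $f$ and $-f$ have the same law, the choice of the local trivialization of $E$ plays no
role, and neither does the fact that an isometry may reverse it. The proof is an adaptation
of \cite{Tassion}. Its constants only depend on $A$.

\subsubsection{A chart and some events}

Fix a point $o\in X$. We use the obvious chart centred at $o$ in the flat cases, and the
central projection onto the tangent plane at $o$ in the round cases. Geodesics become
straight lines. We denote the coordinates by $(x_1,x_2)$ and set $Q_r=[-r,r]^2$. The
symmetries of $Q_r$ belong to $G$.

Let $\gamma(w)=z'+\theta(w-z)$, where $z,z'\in Q_{20r}$ and $\theta$ is a symmetry of the
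square. Let $\tilde\gamma\in G$ be the isometry which maps $z$ to $z'$, maps the direction
$(0,1)$ at $z$ to the direction $\theta(0,1)$ at $z'$, and acts on the orientation as
$\theta$ does. When $\theta$ is the identity, $\tilde\gamma$ maps the vertical line through
$z$ to the vertical line through $z'$ and respects their sides. In the flat cases
$\tilde\gamma=\gamma$. In the round cases, the metric rescaled by $1/r$ converges smoothly
to the Euclidean one as $r/\lambda\to0$. Hence there is an absolute constant $\delta_0>0$
such that for $r\leq\delta_0\lambda$, on $Q_{100r}$,
\begin{itemize}
\item the maps $\tilde\gamma^{\pm1}$ are $2$-Lipschitz and differ from $\gamma^{\pm1}$ by
at most $r/100$;
\item the distance $d$ and the Euclidean one differ by a factor at most $2$.
\end{itemize}
To \emph{move an event by $\gamma$} means to replace it by its image under $\tilde\gamma$,
which has the same probability. All scales below are at most $\delta_0\lambda$.

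Let $\cO_r$ be the event that $Q_{10r}\setminus Q_{4r}$ has a positive circuit. Let $\cR_r$
be the event that a positive path in $[-2.9r,2.9r]\times[-2.6r,2.6r]$ joins the vertical
sides of this rectangle. Let $\cC_r$ be the event that a positive path in $Q_r$ joins the
vertical sides of $Q_r$. By duality and symmetry, $\PP(\cC_r)=1/2$.

On $\cC_r$, let $W_r\in(0,r]$ be the supremum of the numbers $|y|$ such that $(r,y)$ is
joined to the left side by a positive path in $Q_r$. Let $\alpha_r\in(0,r]$ be a median of
$W_r$ conditioned on $\cC_r$. Then
\begin{equation}\label{low}
\PP(\cC_r\text{ and }W_r\leq\alpha_r)\geq1/4,
\end{equation}
and, by reflection in the horizontal axis,
\begin{equation}\label{high}
\PP\big(\text{a positive path in $Q_r$ joins the left side to }
\{r\}\times(\alpha_r/2,r]\big)\geq1/8 .
\end{equation}

Finally, by (C4) there is $\epsilon=\epsilon(A)>0$ such that $f$ is positive on any given
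closed ball of radius $\epsilon$ with probability at least $1/4$. By (\ref{lower}), there
is thus $c_0>0$ such that, for $\lambda\geq\lambda_0$ and all $x$,
\begin{equation}\label{ball}
\PP\big(f>0\text{ on }B(x,2000)\big)\geq c_0 .
\end{equation}

\subsubsection{Three gluing lemmas}

\begin{lem}\label{glue1}
We have $\PP(\cO_r)\geq\PP(\cR_r)^{564\,C_1}$.
\end{lem}

\begin{proof}
By moving $\cR_r$, we see that every horizontal or vertical rectangle of size
$5.6r\times5.4r$ centred in $Q_{20r}$ is crossed lengthwise by a positive path with
probability at least $\PP(\cR_r)$. The rectangle $[-9.8r,9.8r]\times[4.4r,9.8r]$ is the
union of $71$ horizontal ones, each shifted by $0.2r$ from the previous one. Two
consecutive ones overlap in a square, on which we centre a vertical one. If these $141$
rectangles are crossed lengthwise, then so is the long one. Crossings of the long rectangle
and of its three images under the rotations of the square produce $\cO_r$. We conclude by
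(\ref{lower}).
\end{proof}

\begin{lem}\label{glue2}
There exists $c_1\in(0,c_0]$ such that $\alpha_{2r}\leq4\alpha_r$ implies
$\PP(\cO_r)\geq c_1$.
\end{lem}

\begin{proof}
Consider the event in (\ref{high}), its three images under the reflections in the axes and
their product, and the event that a positive path in $Q_r$ joins the horizontal sides. When
these five events occur, the five paths form a connected set $Y\subset Q_r$. This set
touches each vertical side of $Q_r$ above the height $\alpha_r/2$ and below the height
$-\alpha_r/2$.

Cut the segment $\{-2r\}\times[-\alpha_{2r},\alpha_{2r}]$ into $16$ equal pieces, of length
at most $\alpha_r/2$. By (\ref{low}) and symmetry, one of them is joined to the right side
of $Q_{2r}$ by a positive path in $Q_{2r}$ with probability at least $1/64$. Move this event
by the translation which sends the centre $z$ of this piece to $z'=(-r,0)$. With
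probability at least $1/64$, we get a positive path which starts in
$\{-r\}\times[-\alpha_r/2,\alpha_r/2]$, stays in $\{x_1\geq-r\}$ and reaches
$\{x_1\geq2.99r\}$. This path lies in a fixed horizontal strip of height $4.02r$ containing
the horizontal axis. It has to meet $Y$, which separates its starting point from
$\{x_1>r\}$ in the half-plane $\{x_1\geq-r\}$. The same holds for the image of this event
under the reflection in the vertical axis.

When all seven events occur, a positive path joins $\{x_1\leq-2.99r\}$ to
$\{x_1\geq2.99r\}$ within a fixed horizontal strip of height $5.02r$. Once moved by a
vertical translation, this event implies $\cR_r$. By (\ref{lower}),
$\PP(\cR_r)\geq(8^{-4}\cdot2^{-1}\cdot64^{-2})^{C_1}$, and Lemma \ref{glue1} applies.
\end{proof}

We call a scale $a\geq1$ \emph{good} if $\PP(\cO_a)\geq c_1$. By (\ref{ball}), the scale
$1$ is good.

\begin{lem}\label{glue3}
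There exists $c_2\in(0,1)$ such that if $a$ is good, $r\geq10a$ and $\alpha_r\leq a$, then
$\PP(\cO_{r/2})\geq c_2$.
\end{lem}

\begin{proof}
Move the event in (\ref{low}) by the translation which sends $(r,0)$ to the origin. With
probability at least $1/4$, a positive path in $\{|x_2|\leq1.01r\}$ joins
$\{x_1=-1.99r\}$ to $Q_{2a}$. By reflection, the same holds with $\{x_1=1.99r\}$. A circuit
realizing $\cO_a$ lies in $Q_r$ and meets both paths, so that these three events imply
$\cR_{r/2}$. By (\ref{lower}), $\PP(\cR_{r/2})\geq(c_1/16)^{C_1}$, and Lemma \ref{glue1}
applies.
\end{proof}

\subsubsection{Proof of Theorem \ref{circuits}}

\begin{lem}\label{next}
There exists $\Lambda\geq2$ such that if $a$ is good and $\Lambda a\leq\delta_0\lambda$,
then $[2a,\Lambda a]$ contains a good scale.
\end{lem}

\begin{proof}
Choose integers $J$ and $k$ such that $(1-c_2)^{J/C_1}<1/4$ and $2^k\geq10^{J+1}$. Set
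$\Lambda=2^k10^{J+1}$ and $r_j=10^ja$. We claim that $\alpha_{r_j}>a$ for some
$1\leq j\leq J+1$.

Assume the contrary and set $r=r_{J+1}$. By Lemma \ref{glue3}, each of the events
$\cO_{r_j/2}$, $1\leq j\leq J$, has probability at least $c_2$. Their complements are
decreasing and are supported by annuli at mutual distances at least $2$. By (\ref{upper}),
with probability greater than $3/4$, a positive Jordan curve in $Q_{r/2}$ surrounds
$Q_{20a}$. Move this event by the translation which sends the origin to $(r,0)$. With
probability greater than $3/4$, a positive Jordan curve $\Gamma\subset(0,2r)\times(-r,r)$
surrounds the segment $\Sigma=\{r\}\times[-\alpha_r,\alpha_r]$.

This event must intersect the one in (\ref{low}). On the intersection, a positive path in
$Q_r$ joins the left side to $\Sigma$, and therefore meets $\Gamma$. From a meeting point,
follow $\Gamma$ until it first hits the line $\{x_1=r\}$. This arc stays in $Q_r$ and ends
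on the right side, outside $\Sigma$. Thus $W_r>\alpha_r$, a contradiction which proves the
claim.

Let now $r=r_j$ be such that $\alpha_r>a$, so that $\alpha_r>2^{-k}r$. If we had
$\alpha_{2^{i+1}r}>4\alpha_{2^ir}$ for all $0\leq i<k$, we would get
$\alpha_{2^kr}>2^kr$, which is impossible. By Lemma \ref{glue2}, one of the scales $2^ir$,
$0\leq i<k$, is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circuits}]
Set $\delta=\delta_0/\Lambda$. For $r\leq1000$ the result follows from (\ref{ball}). For
$1000<r<\delta\lambda$, iterating Lemma \ref{next} from the scale $1$ gives a good scale
$a$ with $r/(1000\Lambda)\leq a\leq r/1000$. Since $G$ is transitive, every ball $B(y,a)$ is
surrounded by a positive Jordan curve in $B(y,30a)$ with probability at least $c_1$. Cover
the circle of centre $x$ and radius $3r/2$ by such balls centred on it, their number being
bounded in terms of $\Lambda$. By (\ref{lower}), all of them are surrounded in this way
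with probability at least some $c>0$. In that case no negative path crosses the annulus,
which thus has a positive circuit.
\end{proof}

\subsection{Circuits without symmetries}

\begin{prop}\label{nosym}
Let $f$ be as in Example \ref{stationary}. Almost surely, every compact subset of $\R^2$ is
surrounded by a positive Jordan curve and by a negative one.
\end{prop}

We use a theorem of F.~Severo \cite{Severo}: if a stationary ergodic Gaussian field has a
$C^8$ covariance, a non-degenerate one-jet and a spectral density bounded from below near
the origin, then its nodal set almost surely has at most one unbounded component. This
applies to $f$, which is ergodic because its spectral measure has no atom. The splitting of
arcs below is borrowed from the variant of Zhang's argument given in \cite{GHZ} for
positively associated models.

\begin{proof}
By symmetry it suffices to treat positive curves. The event in question is invariant under
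translations. If it is not almost sure, it is thus negligible, and there is $r$ such that a
positive curve surrounds $B(0,r)$ with probability at most $8^{-4C_1^2}$.

Let $R>r$. For a closed arc $I$ of $\partial B(0,r)$, let $q(I)$ be the probability that no
negative path in $\{r\leq|x|\leq R\}$ joins $I$ to $\partial B(0,R)$. By duality, the whole
circle satisfies $q\leq8^{-4C_1^2}$. Since $f$ almost surely does not vanish at a given
point, $q(I)$ depends continuously on the endpoints of $I$. We can thus cut any arc $I$
into two arcs such that $q(I')=q(I'')$, and (\ref{lower}) then gives
$q(I')\leq q(I)^{1/(2C_1)}$. Two rounds of cutting divide the circle into four arcs with
$q\leq1/8$.

The same bounds hold for positive paths. With probability at least $1/2$, the annulus is
therefore crossed by four paths of alternating signs, hence by four disjoint nodal arcs. By
Fatou's lemma, with probability at least $1/2$ this happens for infinitely many integers
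$R$. Now only finitely many nodal components meet $\overline B(0,r)$. For large $R$, a
compact one contains no arc crossing the annulus, and an unbounded one, being a properly
embedded line, contains at most two disjoint such arcs. So there are at least two unbounded
components, contrary to Severo's theorem.
\end{proof}

\section{Random eigensections of an elliptic operator}

\subsection{Proof of Theorem \ref{corr}}

Let $X_L$ be the manifold $M$ with the distance $\lambda d$ and the density $\lambda^n|dy|$.
Let $H_L$ be the space $U_L$ with the norm of $L^2(X_L,E)$. The associated Gaussian section
is $f=\lambda^{-n/2}s$. Theorem \ref{corr} follows from Theorem \ref{abstract} and from the
next proposition.

\begin{prop}\label{ULcontrolled}
There exists $A$ such that $H_L$ is $A$-controlled for all large $L$.
\end{prop}

\begin{proof}
All distances and integrals are those of $X_L$, and $C$ denotes constants independent of
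$L$. Condition (C1) is clear. Let $T_\lambda$ be the smooth spectral projector of
\S\ref{A1}. It maps $L^2$ to $U_L$ with norm at most one, and $T_{2\lambda}$ is the
identity on $U_L$. By Lemma \ref{kernel}, the kernels of both operators on $X_L$ are
bounded by $C(1+d(x,y))^{-2n-2}$. Hence every $h\in U_L$ satisfies
\[
h^*(x)\leq C\int(1+d(x,y))^{-2n-2}|h(y)|\,dy ,
\]
and (C2) follows from Schur's test.

Let us check (C3) with $T=T_\lambda$. Note that
$\int_{d(x,y)\geq r}|T(x,y)|\,dy\leq C/r$. Choose $r_0>0$ and finitely many smooth sections
$\tau_j$ of $E$, independent of $L$, such that $|\tau_j|\leq1$ and such that on every ball
of $X_L$ of radius $r_0\lambda$ one of them has norm one. For large $L$, Lemma \ref{kernel}
gives $\sup|T\tau_j-\tau_j|\leq1/8$ for all $j$. Let $\nu$ be a continuous unit section
over $B(x,r)$. If $r\leq r_0\lambda$, then $\nu=\pm\tau_j$ for some $j$, and the quantity
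to be estimated is at most $1/8+C/r$. If $r>r_0\lambda$, a comparison with the ball of
radius $r_0\lambda$ bounds it by $1/8+2C/(r_0\lambda)$, which is less than $1/4$ for large
$L$.

Finally, we use the asymptotics of the derivatives of the spectral function on the
diagonal, \cite[Theorem 2.3 and Proposition 2.7]{GW1}. They show that for large $L$ the
one-jet of $f$ is non-degenerate, that $\EE|f(x)|^2\geq1/C$, and that
$\EE|\nabla^jf(x)|^2\leq C_j$ for all $j$. The Sobolev inequality on unit balls then gives
\begin{equation}\label{gradient}
\EE\sup_{B(x,1)}|\nabla f|^2\leq C ,
\end{equation}
whence (C4).
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

The law of $s$ is $G$-invariant. By Proposition \ref{ULcontrolled} and Theorem
\ref{circuits}, there are $c,\delta>0$ such that for all large $L$, all $x\in M$ and all
$r<\delta$, the annulus $B(x,2r)\setminus B(x,r)$ of $M$ has a circuit of any prescribed
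sign with probability at least $c$.

The bundle $E$ is trivial near each ribbon, since a two-sided simple closed curve of the
projective plane is contractible. We fix trivializations. In $V_i\cong I\times[0,1]$, let
$\Gamma_i^+=I\times\{1/3\}$ and $\Gamma_i^-=I\times\{2/3\}$. Cover each of these $2k$
curves by finitely many balls of radius $r<\delta$ centred on it. We choose $r$,
independently of $L$, so small that the closed $2r$-neighbourhoods of the curves are
disjoint, lie in the domains of the trivializations and avoid the sides $I\times\{0,1\}$ of
the ribbons.

For each ball $B(x,r)$ centred on $\Gamma_i^\pm$, consider the event that
$B(x,2r)\setminus B(x,r)$ has a circuit of sign $\pm$. All these events are
$(D,\nu)$-increasing, where $D$ is the union of the above neighbourhoods and $\nu=\pm1$
near the one of $\Gamma_i^\pm$. For large $L$, this section is well defined on the
$\rho/\lambda$-neighbourhood of $D$. By Theorem \ref{corr}, the events occur simultaneously
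with a probability bounded from below. In that case, every path of $V_i$ from
$I\times\{0\}$ to $I\times\{1\}$ meets a positive circuit and a negative one, hence meets
$\suz$. This proves the lower bound.

For the upper bound, pick distinct points $p,p'\in I$ for the ribbon $V_1$. In the same
way, with a probability bounded from below, each ball of a fixed finite cover of
$\{p\}\times[0,1]$ is surrounded by a small positive circuit which leaves
$\{p'\}\times[0,1]$ outside. Then no component of $\suz$ meets both segments, so that
$\suz$ does not run along $V_1$. \qed

\subsection{Proofs of Theorems \ref{nests} and \ref{general}}

For $x\in M$, let $K_x=\{\xi\in T_x^*M\mid\sigma_P(\xi)\leq1\}$, and let $F_x$ be the
stationary Gaussian field on $T_xM$ with covariance
\begin{equation}\label{Fx}
(2\pi)^{-2}\int_{K_x}e^{i\langle u-v,\xi\rangle}|d\xi| ,
\end{equation}
where $|d\xi|$ is dual to $|dy|$. Since $K_x$ is a compact symmetric neighbourhood of the
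origin, $F_x$ satisfies (\ref{density}). In an isometric trivialization of $E$ near $x$, we
set $f_{x,L}(u)=\lambda^{-1}s(\exp_x(u/\lambda))$. By Lemma \ref{coupling}, if
$R_L=\lambda^{1/30}$, the two fields can be coupled so that
\begin{equation}\label{close}
\PP\Big(\sup_{B(0,R_L)}|f_{x,L}-F_x|\geq1/R_L\Big)\underset{L\to\infty}{\longrightarrow}0,
\qquad\text{uniformly in }x .
\end{equation}

\begin{proof}[Proof of Theorem \ref{nests}]
The fields $F_x$ are multiples of a single isotropic field, by factors bounded from above
and below. All constants below are thus uniform in $x$. Let $2r\leq R_L$. By Theorem
\ref{circuits}, the annulus $B(0,2r)\setminus B(0,r)$ has a circuit on which $F_x>0$ with
probability at least $c$. Let $\cA$ be the set of functions which exceed $1/R_L$ on some
circuit of this annulus.

Lemma \ref{majorant}, applied to $a=R_L^{-1}\mathbf 1_{B(0,R_L+1)}$, gives an element $h$
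of the Cameron--Martin space of $F_x$ such that $h\geq1/R_L$ on $B(0,R_L)$, with $\|h\|$
bounded independently of $L$. The Cameron--Martin formula and the Cauchy--Schwarz
inequality yield
\[
c\leq\PP(F_x+h\in\cA)\leq e^{\|h\|^2/2}\,\PP(F_x\in\cA)^{1/2}.
\]
Together with (\ref{close}), this gives $c'\in(0,1)$ such that for large $L$ and all
$r\leq R_L/2$, the annulus $B(x,2r/\lambda)\setminus B(x,r/\lambda)$ has a circuit on which
$s$ has a prescribed sign with probability at least $c'$.

Choose $J$ such that $(1-c')^{J/C_1}\leq2^{-5}$. Let $N\geq0$ be the largest integer such
that $2\cdot10^{4NJ}\leq R^{1/30}$. We may assume that $R$ is larger than any fixed
constant, at the cost of increasing $C$, so that $N$ exists. Divide the annuli
corresponding to $r=10^j$, $1\leq j\leq4NJ$, into $4N$ blocks of $J$ consecutive ones. We
say that the $b$-th block \emph{fails} if none of its annuli has a circuit of sign
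$(-1)^b$. By (\ref{upper}), any $N$ given blocks all fail with probability at most
$2^{-5N}$. Hence, with probability at least $1-2^{-N}$, fewer than $N$ blocks fail.

In that case, at least $N$ of the $2N$ pairs of blocks $(2i-1,2i)$ contain circuits of both
signs. In each such pair, these circuits are separated by a component of $\suz$, which
bounds a disc containing $x$. Since $N$ is at least a constant times $\log R$, this proves
the first assertion for some $\eta\in(0,1]$.

Let $p_{R,L}(x)$ be the probability that the component of $x$ in $M\setminus\suz$ is not
contained in $B(x,R/\lambda)$. Either the largest component lies in a ball of radius
$R/\lambda$, or this event occurs at each of its points. Its expected area is thus at most
\begin{equation}\label{area}
CR^2\lambda^{-2}+\int_Mp_{R,L}(x)\,|dx| .
\end{equation}
By the first assertion, $p_{R,L}\leq CR^{-\eta}$. It remains to take $R=\sqrt\lambda$.
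\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\epsilon\in(0,1)$ and choose $J$ such that $(1-\epsilon/2)^{J/C_1}\leq\epsilon/2$. In
a chart of $M$, fix $J$ disjoint closed concentric annuli, and let $L$ be large. Assume
that one of them has a positive circuit with probability at most $\epsilon/2$. Then with
probability at least $1-\epsilon$ it has no circuit of either sign, and a nodal arc crosses
it. Otherwise, by (\ref{upper}), with probability at least $1-\epsilon$ some annulus has a
positive circuit and some annulus has a negative one. These circuits are separated by a
component of $\suz$ which surrounds the central disc. In both cases we get a component
whose diameter is bounded from below independently of $L$.

For the second assertion, fix $x$ and $R$. The existence in $B(0,R)$ of Jordan curves of
both signs surrounding the origin is an open condition in the uniform topology. By
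(\ref{close}), $\limsup_Lp_{R,L}(x)$ is at most the probability that this condition fails
for $F_x$. This probability tends to zero as $R\to\infty$, by Proposition \ref{nosym}. We
conclude by letting $L\to\infty$ and then $R\to\infty$ in (\ref{area}), using Fatou's lemma
and dominated convergence.
\end{proof}

\section{Examples}

\subsection{Random real plane curves}

Equip the space of real homogeneous polynomials of degree $\ell$ in three variables with the
Gaussian measure of the scalar product of $L^2(S^2)$. This is the real Fubini--Study
ensemble of \cite{LL,SW}. It differs from the Kostlan ensemble of \cite{BMW}, whose local
limit is positively correlated.

\begin{cor}
Let $Z_\ell\subset\R P^2$ be a random curve of degree $\ell$ of this ensemble.
\begin{enumerate}
\item Given finitely many disjoint smoothly embedded closed annuli in $\R P^2$, the
probability that each of them contains an oval of $Z_\ell$ isotopic to its core stays
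bounded away from zero as $\ell\to\infty$.
\item There exists $\eta>0$ such that, with probability $1-O(\ell^{-\eta})$, a given point
lies inside a nest of $Z_\ell$ of depth at least $\eta\log\ell$.
\end{enumerate}
\end{cor}

\begin{proof}
On the sphere, these polynomials are the sums of spherical harmonics of degrees
$\ell,\ell-2,\dots$ They form the space $U_L$, with $L=\ell(\ell+1)$, of the Laplacian of
$\R P^2$ acting on functions if $\ell$ is even and on the tautological bundle if $\ell$ is
odd. Theorems \ref{main} and \ref{nests} apply.
\end{proof}

\subsection{Stationary planar fields}

\begin{thm}\label{plane}
Let $f$ be a centred stationary Gaussian field on $\R^2$ whose spectral density $\phi$
satisfies (\ref{density}). Then almost surely all its nodal lines and nodal domains are
bounded. Assume in addition that $\phi$ is invariant under the symmetries of the square.
Then the following holds, with positive constants $c,C,\eta$ independent of $R$.
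\begin{enumerate}
\item For every ribbon $V$ and all large $R$, the probability that $f^{-1}(0)$ runs along
the dilated ribbon $RV$ lies in $[c,1-c]$.
\item For all $R\geq2$, the probability that a nodal line joins $B(0,1)$ to
$\partial B(0,R)$ lies between $cR^{-1}$ and $CR^{-\eta}$.
\item For every $u>0$, the probability that a path in $\{f\geq u\}$ joins $B(0,1)$ to
$\partial B(0,R)$ is at most $Ce^{-cR}$.
\end{enumerate}
\end{thm}

Nothing is assumed on the sign or on the integrability of the covariance. The theorem
applies for instance to the planar sections of the monochromatic random wave of $\R^N$,
$N\geq4$, for which $\phi$ is proportional to $(1-|\xi|^2)^{(N-4)/2}$ on the unit disc. For
non-negative covariances, the boundedness of the nodal lines is due to K.~Alexander
\cite{Alexander}. The third item answers a question of \cite{MRV} for these fields.

\begin{proof}
Boundedness follows from Proposition \ref{nosym}. The first item is proved as in
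\S\ref{proofmain}, all balls being dilated by $R$, using Theorems \ref{abstract} and
\ref{circuits}.

A nodal line as in the second item excludes a positive circuit in each of the annuli
$B(0,2\cdot10^j)\setminus B(0,10^j)$, $j\geq1$, contained in $B(0,R)$. Theorem
\ref{circuits} and (\ref{upper}) thus give the upper bound. For large $R$, by the first
item, a nodal arc crosses $[-2R,2R]\times[0,R]$ lengthwise with probability at least $c$.
It then meets one of $O(R)$ unit discs covering $\{0\}\times[0,R]$ and goes to distance $R$
from its centre. This gives the lower bound, which extends to all $R\geq2$ by monotonicity.

For the third item, we use the following result of \cite{MRV}. It applies because $f$ is
$C^3$ and has the symmetries of the square, its covariance tends to zero, and $\phi>0$ on a
disc. Along some sequence $r\to\infty$, the probability that $\{f\geq u\}$ crosses a
rectangle of size $r\times4r$ in the short direction tends to zero.

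Tile the plane by translates of $Q_r$. Call a tile \emph{bad} if $\{f\geq u\}$ joins it to
the boundary of the concentric translate of $Q_{2r}$. We can fix $r\geq1$ such that the
probability $\epsilon$ of being bad satisfies $8\epsilon^{1/(9C_1)}\leq1/2$. If $R\geq10r$,
a path as in the statement provides a chain of $k=\lfloor R/(10r)\rfloor$ distinct bad
tiles, starting with $Q_r$, each one touching the next. There are at most $8^k$ chains of
this length. Each of them contains at least $k/9$ tiles whose enlarged squares are at mutual
distances at least $2r$. By (\ref{upper}), the probability is at most
$8^k\epsilon^{k/(9C_1)}\leq2^{-k}$.
\end{proof}

\section{Some related problems}

Our method uses the low frequencies of $U_L$ in an essential way. If only the eigenvalues
of the Laplacian in a window $[\gamma L,L]$ with $\gamma>0$ are kept, then (\ref{lower}) is
false. Indeed, all functions of this space have mean zero, whereas $M$ is covered by
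finitely many balls on each of which $s$ is positive with positive probability. We therefore
prove nothing for such windows. In particular, the RSW property and the conjecture of
\cite{MRV} for random spherical harmonics and the random plane wave are not settled here.
One may ask whether (\ref{lower}) survives in these cases for crossing events.

We expect Theorem \ref{main} to hold for every operator on every closed surface, for
ribbons over which $E$ is trivial. Theorem \ref{corr} is available in this generality, but
\S\ref{symmetric} requires exact symmetries. Under the hypotheses of Theorem \ref{nests},
our proof provides circuits only up to the scale $\lambda^{-1+1/30}$.

Finally, in higher dimensions, the event that a given homology class of $M$ is represented
by a cycle of $\{s>0\}$ is increasing. Theorem \ref{corr} may thus help to determine the
image of $H_*(\suz)$ in $H_*(M)$, which would complement the estimates of \cite{GW1} on the
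Betti numbers.

\appendix
\section{Appendix}

We modify $P$ on finitely many eigenspaces so that it becomes positive. This smoothing
perturbation does not change $U_L$ for large $L$. Let $e_L$ be the kernel of the orthogonal
projection onto $U_L$, that is, the covariance of $s$. We use H\"ormander's theorem
\cite{Hormander}, see also \cite[\S A.3]{GW1}. In coordinates in which $|dy|$ is the
Lebesgue measure, and uniformly near the diagonal,
\begin{equation}\label{Hor}
e_L(y,z)=(2\pi)^{-n}\int_{\sigma_P(z,\xi)\leq L}e^{i\psi(y,z,\xi)}d\xi+O(\lambda^{n-1}),
\end{equation}
where $\psi$ is real and $\psi(y,z,\xi)=\langle y-z,\xi\rangle+O(|y-z|^2|\xi|)$.

\subsection{Smooth spectral projectors}\label{A1}

The operator $P_1=P^{1/m}$ is a classical elliptic operator of order one \cite{Seeley}. Let
$\chi:\R\to[0,1]$ be smooth, supported in $[-1,1]$ and equal to one on $[-1/2,1/2]$. We set
$T_\lambda=\chi(P_1/\lambda)$.

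\begin{lem}\label{kernel}
For $\lambda\geq1$, the kernel of $T_\lambda$ with respect to $|dy|$ is bounded by
$C\lambda^n(1+\lambda d(x,y))^{-2n-2}$. For every smooth section $\tau$, $T_\lambda\tau$
converges uniformly to $\tau$ as $\lambda\to\infty$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality and (\ref{Hor}), the kernel is bounded by
$e_L(x,x)^{1/2}e_L(y,y)^{1/2}\leq C\lambda^n$. Set $k=n+2$ and
$\varphi_\lambda(t)=\lambda^k(1-\chi(t/\lambda))$. Then
$|\varphi_\lambda^{(j)}(t)|\leq C_j(1+|t|)^{k-j}$ for all $j$, uniformly in $\lambda$. The
functional calculus of $P_1$ maps such a bounded family of symbols to a bounded family of
pseudo-differential operators of order $k$, see \cite[Chapter XII, \S1]{Taylor} and
\cite{Fischer}. The kernels of such a family are uniformly $O(d(x,y)^{-n-k})$ off the
diagonal \cite[Chapter VI, \S4]{Stein}. Since
$T_\lambda=\mathrm{Id}-\lambda^{-k}\varphi_\lambda(P_1)$, the kernel of $T_\lambda$ is
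bounded by $C\lambda^n(\lambda d(x,y))^{-2n-2}$, which proves the first assertion.

For the second one, $P_1^j(T_\lambda\tau-\tau)=(T_\lambda-\mathrm{Id})P_1^j\tau$ tends to
zero in $L^2$ for every $j$. We conclude by ellipticity and the Sobolev inequality.
\end{proof}

\subsection{Coupling with the local limit}

\begin{lem}\label{coupling}
Let $n=2$. For large $L$, all $x\in M$ and $1\leq R\leq\sqrt\lambda$, the fields $f_{x,L}$
and $F_x$ can be coupled so that
\[
\EE\sup_{B(0,R)}|f_{x,L}-F_x|\leq CR^3\lambda^{-1/6},
\]
where $C$ does not depend on $x$, $R$ and $L$. In particular, (\ref{close}) holds.
\end{lem}

\begin{proof}
In (\ref{Hor}), take $y=\exp_x(u/\lambda)$ and $z=\exp_x(v/\lambda)$ with $|u|,|v|\leq R$,
and rescale $\xi$ by $\lambda$. The phase becomes $\langle u-v,\xi\rangle+O(R^2/\lambda)$,
and the domain of integration differs from $K_x$ by a set of measure $O(R/\lambda)$. The
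covariance of $f_{x,L}$ thus differs from (\ref{Fx}) by at most $\kappa=CR^2/\lambda$ on
$B(0,R)$.

Let $\epsilon=\lambda^{-1/6}$ and choose an $\epsilon$-dense subset of $B(0,R)$ with
$N\leq CR^2\epsilon^{-2}$ points. The covariance matrices $\Sigma$ and $\Sigma'$ of the two
fields on this set satisfy, in operator norm,
\[
\|\Sigma^{1/2}-\Sigma'^{1/2}\|\leq\|\Sigma-\Sigma'\|^{1/2}\leq(N\kappa)^{1/2}.
\]
Realize their values on this set as $\Sigma^{1/2}\zeta$ and $\Sigma'^{1/2}\zeta$, with the
same standard Gaussian vector $\zeta\in\R^N$, and extend each field according to its
conditional law. On the finite set, the expected maximal difference is at most
$N\kappa^{1/2}$. By (\ref{gradient}) and its analogue for $F_x$, summed over $O(R^2)$ unit
discs, the expected supremum of each gradient on $B(0,R)$ is at most $CR$. The total error
is thus at most $N\kappa^{1/2}+C\epsilon R\leq CR^3\lambda^{-1/6}$. For $R=R_L$, Markov's
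inequality bounds the probability in (\ref{close}) by
$CR_L^4\lambda^{-1/6}=C\lambda^{-1/30}$.
\end{proof}

\end{document}
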